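\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\mathrm{Hess}}

\begin{document}

\title[Ricci curvature and contractible manifolds]{Positive Ricci curvature on contractible manifolds that are not Euclidean}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
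For every $n\geq 5$ we construct a complete Riemannian $n$-manifold with positive Ricci curvature and Euclidean volume growth which is
\begin{itemize}
\item[(i)] contractible;
\item[(ii)] not simply connected at infinity, and hence not homeomorphic to $\R^n$.
\end{itemize}
For $n\geq 8$ there are infinitely many homeomorphism types of such manifolds.
\end{abstract}

\section{Introduction}

Every dimension $n\geq 3$ contains contractible open manifolds other than $\R^n$, and it is a classical problem to decide which curvature conditions exclude them. Non-negative sectional curvature does, by the soul theorem of J. Cheeger and D. Gromoll \cite{CG72}. In dimension three non-negative Ricci curvature is enough, by the work of R. Schoen and S.-T. Yau \cite{ScY82} and G. Liu \cite{Li13}. Characterisations of Euclidean space among tame contractible manifolds of dimension four to seven, in terms of scalar or bi-Ricci curvature, are the subject of the recent papers \cite{CMM24,Sw25,Sw26}.

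In higher dimensions, a complete manifold with $\Ric\geq0$ whose asymptotic volume ratio is close enough to $1$ is contractible by G. Perelman \cite{Pe94}, and diffeomorphic to $\R^n$ by J. Cheeger and T. Colding \cite{CC97}. Without this closeness the topology can be very complicated \cite{ShY91,Pe97,Me00}. Moreover, the cross-section at infinity need not be simply connected. In dimension four, under Euclidean volume growth, it is a spherical space form \cite{BPS24}, and every spherical space form occurs \cite{Zh24}. In all these constructions, however, the new topology is visible in the homotopy type of the manifold.

This leaves the following basic question: must a complete contractible $n$-manifold with $\Ric\geq0$ be homeomorphic to $\R^n$, at least if it has Euclidean volume growth? To our knowledge, no counterexample was known in any dimension. We show that the answer is negative for all $n\geq5$.

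\begin{maintheorem}\label{T:open}
For every $n\geq5$ there is a smooth complete Riemannian manifold $(M^n,g)$ such that
\begin{itemize}
\item[i)] $\Ric_g>0$, and $g$ has Euclidean volume growth and quadratic curvature decay;
\item[ii)] $M$ is contractible;
\item[iii)] $M$ is not homeomorphic to $\R^n$.
\end{itemize}
For every $n\geq8$ there are infinitely many pairwise non-homeomorphic such manifolds.
\end{maintheorem}

The manifold $M$ arises as one half of a sphere. Throughout the paper, $\Gamma\subseteq S^3\subseteq\HH$ is the binary icosahedral group, of order $120$, acting by left multiplication, and $P=S^3/\Gamma$ is the Poincar\'e homology sphere. We deduce Theorem \ref{T:open} from a statement about closed manifolds.

\begin{maintheorem}\label{T:closed}
For every $n\geq5$ there are a compact contractible manifold $W^n$ with $\pi_1(\partial W)\cong\Gamma$ and a metric of positive Ricci curvature on the double
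\[ W\cup_{\partial W}W\cong S^n \]
such that the reflection in $\partial W$ is an isometry, and the totally geodesic hypersurface $\partial W$ has positive Ricci curvature in the induced metric. For every $n\geq8$, infinitely many homotopy types of $\partial W$ occur.
\end{maintheorem}

A compact $3$-manifold with $\Ric\geq0$ and strictly convex boundary is a ball \cite{FL14}. In dimensions $n\geq5$ this fails even among contractible manifolds:

\begin{maincorollary}\label{C:convex}
For every $n\geq5$ there is a compact contractible $n$-manifold with positive Ricci curvature and strictly convex boundary that is not homeomorphic to a disc. Its boundary is a non-simply connected homology sphere, which can be realised as a totally geodesic hypersurface of index one for a metric of positive Ricci curvature on $S^n$.
\end{maincorollary}

Our strategy comes from the work of D. Maximo, P. Reiser and D. Semola \cite{MRS25} on minimal hypersurfaces of index one. They perform surgery on a short circle factor equivariantly with respect to a reflection, and keep track of the intrinsic curvature of the fixed hypersurface. They then use that the metric can be prescribed to second order along a totally geodesic hypersurface. In \cite{MRS25} the reflection acts on the circle, and the hypersurface has positive scalar curvature. Here it acts on the other factor, and we keep the \emph{Ricci} curvature of the hypersurface positive. The same deformation then allows us to replace one half of the manifold by a conical end.

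The metric in Theorem \ref{T:closed} is obtained in three steps. First, we perform an equivariant surgery on the circle factor of the orbifold $(S^4/\Gamma)\times S^1$. To control the Ricci curvature of the hypersurface, we replace the Sha--Yang surgery \cite{ShY91} used in \cite{MRS25} by one modelled on the Taub--NUT metric (Proposition \ref{P:surgery}). Each half of the resulting orbifold contains one singular circle. Second, we resolve this circle by a bundle of $E_8$ gravitational instantons whose monodromy has the characteristic polynomial of a Coxeter element. This kills $\Gamma$ and creates no homology, which gives the case $n=5$. Third, we repeat the surgery to raise the dimension. Both gluings rest on a deformation result (Proposition \ref{P:deformation}) that changes the metric to \emph{first} order along a submanifold of codimension at least three.

Several ingredients have precedents. Contractible manifolds with non-simply connected boundary go back to M. Newman \cite{Ne48}. Gravitational instantons were glued into metrics of positive Ricci curvature by M. Anderson \cite{An90}. Our surgery metric is a variant of the Gibbons--Hawking ansatz \cite{GH78}; as far as we recall, a version of this ansatz over $S^3$ is used to produce positive Ricci curvature in \cite{BNS26}. Conformal factors depending on a distance function were used to gain Ricci curvature in \cite{Eh76,SW15}.

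Theorem \ref{T:closed} has no analogue in dimension four. A homology $3$-sphere of positive Ricci curvature is $S^3$ or $P$ by \cite{Ha82}, and $P$ bounds no smooth contractible manifold by Rokhlin's theorem. Thus our method leaves one case untouched:

\begin{question}
Is every complete contractible $4$-manifold with $\Ric\geq0$ homeomorphic to $\R^4$?
\end{question}

Section \ref{S:prel} contains the deformation results. In Section \ref{S:proof} we carry out the three steps and deduce the results stated above. The facts needed about the $E_8$ instanton are derived from Kronheimer's theorems in Appendix \ref{appendix}.

\section{Preliminaries}\label{S:prel}

Let $X$ be a closed connected manifold or orbifold. A \emph{reflection} of $X$ is an involution $\iota$ whose fixed point set $Y$ is a connected hypersurface in the regular part, dividing $X$ into two halves $A$ and $\iota(A)$ with common boundary $Y$. We call a metric $g$ on $X$ \emph{doubly positive} if it is $\iota$-invariant and both $g$ and $g|_Y$ have positive Ricci curvature. In this case $Y$ is totally geodesic.

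We fix a smooth non-increasing function $\chi\colon\R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. We will use two known deformation results.

\begin{enumerate}
\item[(D1)] Let $g$ have positive Ricci curvature. Let $g_1$ be a metric of positive Ricci curvature defined near a closed submanifold, with the same $1$-jet as $g$ along it. Then there is a metric of positive Ricci curvature that equals $g_1$ near the submanifold and $g$ outside a small neighbourhood of it. See \cite[Theorem 1.10]{Wr02}, \cite{BH22}, and the proof of \cite[Proposition 2.3]{MRS25}.
\item[(D2)] Let $g$ be a metric on a closed connected manifold, invariant under a compact group, with $\Ric\geq0$ everywhere and $\Ric>0$ at some point. Then $g$ is a $C^\infty$-limit of invariant metrics of positive Ricci curvature. See \cite[Theorem A.1]{MRS25} and its proof, which build on \cite{Eh76}.
\end{enumerate}

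The first of these explains our interest in doubly positive metrics.

\begin{lemma}\label{L:end}
Let $g$ be a doubly positive metric on a manifold $X^n$, and let $h=g|_Y$. Then the interior of $A$ has a complete metric of positive Ricci curvature which, outside a compact domain $A_0\cong A$, has the form
\[ dt^2+w(t)^2h\quad\text{on }[0,\infty)\times Y. \]
Here $w'>0$, $w''<0$ and $(n-2)w'^2h<\Ric^h$, and there is $\lambda>0$ with $w'(t)=\lambda+t^{-2}$ for large $t$.
\end{lemma}

\begin{proof}
The Ricci tensor of $dt^2+w(t)^2h$ is
\begin{equation}\label{EQ:warped}
-(n-1)\frac{w''}{w}\,dt^2+\Ric^h-\big((n-2)w'^2+ww''\big)h.
\end{equation}
Use normal coordinates around $Y$, with $t\leq0$ on $A$. Since $Y$ is totally geodesic, the metric $dt^2+\cos^2(t)h$ has the same $1$-jet as $g$ along $Y$. By \eqref{EQ:warped} it has positive Ricci curvature near $Y$. By (D1) we may assume that it equals $g$ for $|t|\leq2t_0$, where $t_0>0$ is so small that $(n-2)\sin^2(t_0)h<\Ric^h$.

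Let $A_0$ be the complement in $A$ of $\{-t_0<t\leq0\}$, and let $0<\lambda<\sin t_0$. Extend the germ of $\cos t$ at $-t_0$ to a function $w$ on $[-t_0,\infty)$ with $w''<0$ and $w'=\lambda+(t+t_0)^{-2}$ for large $t$. Then $\lambda<w'\leq\sin t_0$, so \eqref{EQ:warped} is positive. Finally, shift $t$ by $t_0$.
\end{proof}

In higher codimension we need a version of (D1) in which the first derivatives of the two metrics may differ. Interpolating at distance $\rho$ from the submanifold then creates a curvature error of order $\rho^{-1}$. The next estimate lets us absorb it.

\begin{lemma}\label{L:conformal}
Let $\eta=\frac1{20d}$ and let $g$ be a Riemannian metric on a manifold of dimension $m$, where $2\leq m\leq d$. Let $r$ be a positive smooth function with
\begin{equation}\label{EQ:r}
|\nabla r|<2,\qquad r\,\Hess\, r>-\eta g,\qquad r\Delta r>1.
\end{equation}
Let $\varphi$ be a smooth function of one variable satisfying, on the range of $r$,
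\begin{equation}\label{EQ:phi}
0\leq t\varphi'(t)\leq\eta,\qquad t\varphi''(t)\geq-\eta\varphi'(t).
\end{equation}
Then
\[ \Ric^{e^{-2\varphi(r)}g}\geq\Ric^g+\frac{\varphi'(r)}{2r}\,g. \]
\end{lemma}

\begin{proof}
By the formula for a conformal change \cite[Theorem 1.159]{Be87}, the difference of the two Ricci tensors is
\begin{multline*}
(m-2)\big(\varphi''dr^2+\varphi'\Hess\, r+\varphi'^2dr^2\big)\\
+\big(\varphi''|\nabla r|^2+\varphi'\Delta r-(m-2)\varphi'^2|\nabla r|^2\big)g.
\end{multline*}
By \eqref{EQ:r} and \eqref{EQ:phi}, this is at least
\[ \frac{\varphi'}{r}\Big(-4(m-2)\eta-(m-2)\eta-4\eta+1-4(m-2)\eta\Big)g. \]
The bracket is at least $1-9d\eta>\frac12$.
\end{proof}

\begin{proposition}\label{P:deformation}
Let $(X^d,g)$ have positive Ricci curvature. Let $K$ be a closed submanifold of the regular part, of codimension at least $3$, and let $r$ be the $g$-distance to $K$. Let $g_1$ be a metric defined near $K$ with $\Ric^{g_1}\geq0$ and $g_1=g$ on $TX|_K$. Then there are $\rho>0$, a function $\varphi$, and a metric $\tilde g$ on $X$ with the following properties:
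\begin{enumerate}
\item[(i)] Outside a prescribed neighbourhood of $K$, the metric $\tilde g$ is a constant multiple of $g$.
\item[(ii)] On $\{r\leq\rho\}$ we have $\tilde g=e^{-2\varphi(r)}g_1$. The function $\varphi$ vanishes on $[0,\rho/4]$ and satisfies \eqref{EQ:phi} on $[0,\rho]$. The function $r$ satisfies \eqref{EQ:r} with respect to $g_1$ on $\{0<r\leq\rho\}$.
\item[(iii)] $\Ric^{\tilde g}\geq0$ everywhere and $\Ric^{\tilde g}>0$ on $\{r\geq\rho/2\}$. If $\Ric^{g_1}>0$, then $\Ric^{\tilde g}>0$ everywhere.
\item[(iv)] Every isometry of $g$ that preserves $K$ and $g_1$ preserves $\tilde g$.
\item[(v)] Suppose that $g$ is doubly positive, that $K$ and $g_1$ are $\iota$-invariant, that $K$ is transverse to $Y$, and that $g_1$ and $g_1|_Y$ have positive Ricci curvature. Then $\tilde g$ is doubly positive.
\end{enumerate}
\end{proposition}

\begin{proof}
For small $\rho>0$ set $\bar g_\rho=g+\chi(r/\rho)(g_1-g)$. Since $g_1-g$ vanishes along $K$, there is $C$, independent of $\rho$, such that
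\begin{equation}\label{EQ:interpolation}
|\bar g_\rho-g|\leq Cr,\qquad|\nabla(\bar g_\rho-g)|\leq C,\qquad|\nabla^2(\bar g_\rho-g)|\leq C\rho^{-1}.
\end{equation}
In particular $\Ric^{\bar g_\rho}\geq-C'\rho^{-1}\bar g_\rho$, with $C'$ independent of $\rho$.

Near $K$ we have $r\,\Hess^g r=\Pi+O(r)$, where $\Pi$ is the orthogonal projection onto the tangent spaces of the normal spheres. It has rank at least $2$. By \eqref{EQ:interpolation}, the Levi-Civita connections of $g$ and $\bar g_\rho$ differ by a uniformly bounded tensor. Hence there is $r_0>0$ such that \eqref{EQ:r} holds on $\{0<r\leq r_0\}$ with respect to $\bar g_\rho$ for all $\rho\leq r_0/4$. We also require that $\{r\leq2r_0\}$ lies in a tubular neighbourhood and in the prescribed neighbourhood of $K$.

For $\delta>0$ define $\varphi$ by $\varphi(0)=0$ and
\[ \varphi'(t)=\delta\,t^{-\eta}\,\big(1-\chi(4t/\rho)\big)\,\chi(t/r_0), \]
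and set $\tilde g=e^{-2\varphi(r)}\bar g_\rho$. On $[r_0,\infty)$ the function $\varphi'$ does not depend on $\rho$. We can therefore fix $\delta$, independently of $\rho$, such that $\Ric^{\tilde g}>0$ on $\{r\geq r_0\}$ and $\delta r_0^{1-\eta}\leq\eta$. As $1-\chi(4t/\rho)$ is non-decreasing, \eqref{EQ:phi} holds on $[0,r_0]$. Thus Lemma \ref{L:conformal} applies on $\{0<r\leq r_0\}$.

For $r\leq\rho$ we have $\bar g_\rho=g_1$, and for $r\geq2\rho$ we have $\bar g_\rho=g$. Since $\varphi'>0$ on $[\rho/2,r_0]$, the lemma gives (iii) in these two regions. For $\rho\leq r\leq2\rho$ it gives
\[ \Ric^{\tilde g}\geq\Big(\frac\delta2(2\rho)^{-1-\eta}-C'\rho^{-1}\Big)\bar g_\rho, \]
which is positive when $\rho$ is small. This proves (i)--(iii), and (iv) is clear from the formula for $\tilde g$.

In the situation of (v), the shortest geodesic to $K$ from a nearby point of $Y$ is unique, so it is fixed by $\iota$. Hence $r|_Y$ agrees near $K$ with the distance in $Y$ to $K\cap Y$, whose codimension in $Y$ is at least $3$. Thus $\tilde g|_Y$ is obtained from $g|_Y$ and $g_1|_Y$ by the same formula. It suffices to choose $r_0$, then $\delta$, and then $\rho$ small enough for both $X$ and $Y$.
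\end{proof}

\section{Proof of Theorem \ref{T:closed}}\label{S:proof}

We begin by describing the surgery. Let $\mu\colon\C^2\to\R^3$ be the quadratic Hopf map, normalised by $|\mu(z)|=|z|^2$. Its fibres are the orbits of the scalar circle action. Let $\theta$ be the Hopf connection form on $\C^2\setminus\{0\}$, with integral $2\pi$ over each orbit. Then $d\theta$ is, up to sign, half the pull-back of the area form of $(S^2,ds_2^2)$.

Let $X^d$, $d\geq4$, be a closed manifold, or an orbifold with isolated singular points, with a reflection $\iota$. We call a smooth map $F\colon X\to\R^3$ \emph{admissible} if
\begin{itemize}
\item $F\circ\iota=F$, and $F$ is a non-zero constant near each singular point;
\item $0$ is a regular value of $F$, and $K=F^{-1}(0)$ meets $Y$.
\end{itemize}
Since $dF$ vanishes on the normal of $Y$, the submanifold $K$ is then transverse to $Y$. For $Z\subseteq X$ we set
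\[ Z_F=\{(p,z)\in Z\times\C^2\mid\mu(z)=F(p)\}. \]
The space $X_F$ has dimension $d+1$. It is a circle bundle over $X\setminus K$, with the fibres over $K$ collapsed to points. It is smooth except for one singular circle over each singular point of $X$. The map $(p,z)\mapsto(\iota(p),z)$ is a reflection of $X_F$ with fixed point set $Y_F$ and half $A_F$.

\begin{proposition}\label{P:surgery}
Suppose that $X$ has a doubly positive metric $g$ and that $F$ is admissible. Then, after a modification of $F$ near $K$ that preserves admissibility and $K$, the space $X_F$ has a doubly positive metric. Near each singular circle, this metric is a warped product with circle fibre over a constant multiple of $g$.
\end{proposition}

\begin{proof}
Set $j=\dim K=d-3$. Every formula below also holds on $Y$ or $Y_F$, with $K$ replaced by $K\cap Y$ and $j$ by $j-1$.

\smallskip
\emph{Step 1: a normal form near $K$.} Rescale $g$ so that the induced metrics on $K$ and $K\cap Y$ have Ricci curvature at least $-\frac1{10}$. Write $g_K=g|_K$. The differential of $F$ gives an invariant framing of the normal bundle of $K$. Apply the Gram--Schmidt process to it, and use the normal exponential map to identify a neighbourhood of $K$ with $K\times D^3$. Then $\iota$ acts only on the first factor. In polar coordinates $(r,\omega)$ on $D^3$, consider
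\[ g_1=dr^2+\sin^2(r)ds_2^2+\cos^2(r)g_K. \]
This metric equals $g$ along $K$. Its Ricci curvature is $j+2$ in the directions of $D^3$, and at least
\[ 3-(j-1)\tan^2r-\frac1{10\cos^2r} \]
in the directions of $K$. By Proposition \ref{P:deformation} we may therefore assume that $g=g_1$ near $K$.

Set $x=\sin r$. In our coordinates, the normal derivative of $F$ along $K$ is a triangular matrix with positive diagonal, so its convex combinations with the identity are invertible. Hence interpolating between $F$ and $x\omega$ with a cutoff function of $r$, sufficiently close to $K$, creates no new zeros. We may thus assume that $g=g_1$ and $F=x\omega$ on a neighbourhood of $\{x\leq x_0\}$, where $0<x_0^2\leq\frac1{4d}$.

\smallskip
\emph{Step 2: a subharmonic function.} Define $x_1<x_0$ by $\frac1{2x_1}=\frac1{2x_0}+2$, and let $O=\{x<x_1\}$. We construct a smooth invariant function $G>0$ on $X\setminus K$ with
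\begin{equation}\label{EQ:G}
G=\frac1{2x}\ \text{ on }O\setminus K,\qquad\Delta_XG>0,\qquad\Delta_Y(G|_Y)>0.
\end{equation}

Since $Y$ is connected and meets $O$, there is a smooth function $u$ on $Y$ with $\Delta_Yu=1$ outside $O$. Extend it to an invariant function $\tilde u$ on $X$ which equals $u+\Lambda t^2$ in normal coordinates near $Y$. For large $\Lambda$ we have $\Delta_X\tilde u>0$ on an open invariant neighbourhood $U$ of $Y$.

Let $b\geq0$ be a non-zero smooth function supported in $O\cap\operatorname{int}A$. Solve $\Delta_Xv=1-\Lambda'b$ on $A$ with $v|_Y=0$. By the strong maximum principle, $v>2$ on $A\setminus U$ if $\Lambda'$ is large. Let $\beta$ be smooth and convex, with $\beta=0$ on $(-\infty,1]$ and $\beta'>0$ on $(1,\infty)$. Then $\beta(v)$ vanishes near $Y$, so it extends invariantly to $X$. On $A\setminus O$ we have $\Delta_X\beta(v)\geq\beta'(v)\geq0$, and $\beta'(v)\geq\beta'(2)>0$ outside $U$. For large $\Lambda''$, the function $G_0=\tilde u+\Lambda''\beta(v)$ therefore satisfies both inequalities in \eqref{EQ:G} outside $O$. After scaling it we may assume that $|G_0|<\frac12$.

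The function $\frac1{2x}$ satisfies both inequalities on $\{0<x\leq x_0\}$, because
\[ \Delta_X(1/x)=(j+1)/x,\qquad\Delta_Y(1/x)=j/x. \]
Let $\operatorname{m}(a_1,a_2)$ be a regularised maximum. By this we mean a smooth convex function whose partial derivatives are non-negative with sum $1$, and which equals $\max\{a_1,a_2\}$ when $|a_1-a_2|\geq\frac12$. Set
\[ G=\operatorname{m}\Big(G_0+1+\frac1{2x_0},\ \frac1{2x}\Big)\quad\text{on }\{0<x\leq x_0\}. \]
Near $x=x_0$ this equals the first argument, by which we extend it to the rest of $X$. For $x\leq x_1$ it equals the second argument. A regularised maximum of strictly subharmonic functions is strictly subharmonic, so \eqref{EQ:G} holds.

\smallskip
\emph{Step 3: the metric.} For small $\varepsilon>0$ set
\[ V=1+\varepsilon G,\qquad a=\varepsilon V^{-1/2}. \]
On $O\setminus K$ also define $f,c>0$ by
\[ f^2=x^2V=x^2+\tfrac\varepsilon2x,\qquad c^2=1-f^2. \]
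We take $\varepsilon$ so small that $f^2\leq\frac1{2d}$. Let $\gamma_\varepsilon$ be the metric on $X\setminus K$ that equals
\[ \frac{V}{c^2}\,dx^2+f^2ds_2^2+c^2g_K \]
for $x\leq x_1/2$, equals $g$ outside $O$, and interpolates between the two by means of $\chi(2x/x_1)$. For $\varepsilon=0$ this expression is $g_1$. Hence $\gamma_\varepsilon=g+O(\varepsilon)$ in $C^2$ on $X\setminus\{x<x_1/2\}$. Our metric on $X_F$ is
\[ g_\varepsilon=\gamma_\varepsilon+a^2\theta^2. \]
It is invariant under the reflection. It has the asserted form near the singular circles, since $F$ is constant there.

Over $\{x<x_1/2\}$, the space $X_F$ is the product of $K$ with a ball in $\C^2$, and $x=|z|^2$. There
\[ g_\varepsilon=g_{\mathrm{TN}}+\frac{(x+\varepsilon/2)^2}{c^2}\,dx^2+c^2g_K, \]
where $g_{\mathrm{TN}}=Vdx^2+f^2ds_2^2+a^2\theta^2$ is the Taub--NUT metric. The latter is smooth and Ricci-flat on $\C^2$ \cite{GH78}. Thus $g_\varepsilon$ extends smoothly over $K$.

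\smallskip
\emph{Step 4: curvature away from $K$.} Let $e_0$ be a vertical unit vector and $e$ a horizontal unit vector. The formulae for a Riemannian submersion \cite[Proposition 9.36]{Be87} give
\begin{equation}\label{EQ:submersion}
\begin{aligned}
\Ric(e_0,e_0)&=-\frac{\Delta a}{a}+\frac{a^2}4\sum_{k,l}d\theta(e_k,e_l)^2,\\
|\Ric(e_0,e)|&=\frac1{2a^2}\,\big|d^*(a^3d\theta)(e)\big|,\\
\Ric(e,e)&=\Ric^{\gamma_\varepsilon}(e,e)-\frac{\Hess\,a(e,e)}a-\frac{a^2}2\sum_kd\theta(e,e_k)^2.
\end{aligned}
\end{equation}
Here the operators and the orthonormal frame $(e_k)$ refer to $\gamma_\varepsilon$. Over the compact set $X\setminus\{x<x_1/2\}$, the three expressions are, respectively,
\[ \tfrac\varepsilon2\Delta_XG+O(\varepsilon^2),\qquad O(\varepsilon),\qquad\Ric^g(e,e)+O(\varepsilon). \]
The first and third are positive, and their product is bounded below by a positive multiple of $\varepsilon$. The square of the second is $O(\varepsilon^2)$. So the Ricci curvature is positive there for small $\varepsilon$. The same argument applies to $Y_F$, using $\Delta_Y(G|_Y)>0$ and $\Ric^{g|_Y}>0$.

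\smallskip
\emph{Step 5: curvature near $K$.} For $0<x\leq x_1/2$, let a dot denote $V^{-1/2}\frac d{dx}$, the radial arc length derivative of $g_{\mathrm{TN}}$. Let a prime denote that of $g_\varepsilon$, so that $u'=c\dot u$. By \eqref{EQ:submersion}, the Ricci tensor of $g_\varepsilon$ has no mixed terms between the radial direction, the circle, $S^2$ and $K$. On unit vectors in these four directions it takes the values
\begin{align*}
R_1&=-\frac{a''}a-2\frac{f''}f-j\frac{c''}c,\\
R_2&=q-\frac{a''}a-\frac{a'}a\Big(2\frac{f'}f+j\frac{c'}c\Big),\\
R_3&=\frac{1-f'^2}{f^2}-q-\frac{f''}f-\frac{f'}f\Big(\frac{a'}a+j\frac{c'}c\Big),\\
R_4&=\frac\kappa{c^2}-\frac{c''}c-\frac{c'}c\Big(\frac{a'}a+2\frac{f'}f+(j-1)\frac{c'}c\Big).
\end{align*}
Here $q=a^2/(8f^4)$, and $\kappa\geq-\frac1{10}$ is a Ricci curvature of $g_K$. The Ricci-flatness of $g_{\mathrm{TN}}$ says that $R_1,R_2,R_3$ vanish when $j=0$ and primes are replaced by dots. We also have
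\[ c'=-f\dot f,\qquad c''=-c(\dot f^2+f\ddot f),\qquad u''=c^2\ddot u-f\dot f\dot u\quad\text{for }u=a,f. \]
Writing $B=f\dot f\dot a/a$ and using $1-c^2=f^2$, we obtain
\begin{align*}
R_1&=B+2\dot f^2+j(\dot f^2+f\ddot f),\\
R_2&=f^2q+(j+1)B,\\
R_3&=1-f^2q+(j+1)\dot f^2,\\
R_4&=\frac\kappa{c^2}+B+f\ddot f+\Big(3-(j-1)\frac{f^2}{c^2}\Big)\dot f^2.
\end{align*}
The definitions of $f$ and $a$ give
\[ \dot f=\frac{x+\varepsilon/4}{x+\varepsilon/2}\geq\frac12,\qquad\ddot f\geq0,\qquad B\geq0,\qquad f^2q=\frac{\varepsilon^2}{8(x+\varepsilon/2)^2}\leq\frac12. \]
Together with $f^2\leq\frac1{2d}$, this yields $R_1,R_3\geq\frac12$ and $R_4\geq\frac12-\frac15$. Also $R_2\geq f^2q>0$, and $f^2q\to\frac12$ as $x\to0$. By continuity the Ricci curvature is positive on $K$ as well. The same computation applies to $Y_F$, so $g_\varepsilon$ is doubly positive.
\end{proof}

Next we specify $F$. Let $N^{d-3}$ be a compact manifold with non-empty boundary, and suppose that $N\times D^2$ is embedded in $Y$. Add an open collar to $N$ to obtain $N^+$. A small invariant neighbourhood of $N\times\{0\}$ in $X$ can then be identified with $N^+\times\R^2\times\R$, with coordinates $(y,v,t)$ in which $\iota$ changes the sign of $t$. Choose $b\colon N^+\to\R$ with $\{b\leq1\}=N$ and with $1$ as a regular value. Let $\beta$ be an invariant cutoff function, compactly supported in this neighbourhood and equal to $1$ near $\{b+t^2\leq1,\ v=0\}$. Set
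\begin{equation}\label{EQ:F}
F=(1-\beta)\,(1,0,0)+\beta\,\big(b(y)+t^2-1,\ v\big).
\end{equation}
If $F=0$, then $v=0$ and $b+t^2\leq1$, and so $\beta=1$. Hence $F$ is admissible, with $K=\{b+t^2=1,\ v=0\}$. In particular $K\cap Y=\partial N$, and $K\cap A$ is homeomorphic to $N$.

We call a space \emph{acyclic} if it has the integral homology of a point.

\begin{lemma}\label{L:topology}
Let $F$ be admissible.
\begin{enumerate}
\item[(i)] Let $Z$ be either $Y$, or $A$ with small open balls around its singular points (if any) removed. Then the projection induces an isomorphism $\pi_1(Z_F)\to\pi_1(Z)$.
\item[(ii)] If the spaces $A$ and $K\cap A$ are acyclic, then so is $A_F$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $K\cap Z$ has codimension $3$ in $Z$ and codimension $4$ in $Z_F$, so removing it changes neither fundamental group. The complements form a circle bundle. Its fibre is null-homotopic, because near $K$ it is a Hopf circle in a normal $3$-sphere. This proves (i).

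For (ii), let $A^\circ$ be the complement in $A$ of an open tubular neighbourhood of $K\cap A$, and let $S\subseteq A^\circ$ be the normal sphere bundle. By excision, $H_*(A^\circ,S)\cong H_*(A,K\cap A)=0$. The relative Gysin sequence gives $H_*(A^\circ_F,S_F)=0$. By excision again, $H_*(A_F,K\cap A)=0$.
\end{proof}

We can now treat the lowest dimension.

\begin{proposition}\label{P:five}
There is a closed $5$-manifold with a reflection and a doubly positive metric, whose half $W$ is contractible and satisfies $\pi_1(\partial W)\cong\Gamma$.
\end{proposition}

\begin{proof}
Let $X=S^4/\Gamma$, where $S^4\subseteq\HH\oplus\R$ is round, and let $\iota$ change the sign of the last coordinate. Then $Y=P$, the half $A$ is a cone over $P$, and the metric is doubly positive. Define $F$ by \eqref{EQ:F}, with $N$ an interval and $N\times D^2$ a small ball in $P$. Proposition \ref{P:surgery} gives a doubly positive metric $g$ on $X_F$. Each half of $X_F$ contains one singular circle. We treat the two circles symmetrically.

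Let $\ell$ be the length of a singular circle. Normal coordinates on the base of the warped product identify a neighbourhood of this circle with a neighbourhood of $\{v=0\}$ in $(\HH/\Gamma)\times\R/\ell\Z$. In the coordinates $(v,u)$, the distance to the circle is $r=|v|$, and $g=|dv|^2+du^2$ along the circle. Let $\xi\in\operatorname{Im}\HH$ be given by Lemma \ref{L:torus} below. The metric
\begin{equation}\label{EQ:flat}
g_1=|dv-v\xi\,du|^2+du^2
\end{equation}
is flat and $\Gamma$-invariant, and it equals $g$ along the circle. We apply Proposition \ref{P:deformation} in the local $\Gamma$-cover. By (i) and (iv) we obtain a metric $\tilde g$ on $X_F$, which is a constant multiple of $g$ away from the singular circles. Let $\rho$ and $\varphi$ be as in that proposition.

By Lemma \ref{L:torus}, the region $\{\rho/8\leq r\leq\rho\}$ embeds into Ricci-flat manifolds $T_i$ so that the induced metrics $g_{1,i}$ converge smoothly to $g_1$. The image of $\{r=\rho/8\}$ bounds a compact domain $T\subseteq T_i$. We replace $\{r\leq\rho/8\}$ by $T$ with its Ricci-flat metric. On $\{\rho/8\leq r\leq\rho\}$ we use the metric
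\[ e^{-2\varphi(r)}\big(g_1+\chi(2r/\rho)(g_{1,i}-g_1)\big), \]
and elsewhere we keep $\tilde g$. Since $\varphi=0$ on $[0,\rho/4]$, this defines a smooth invariant metric on a closed manifold.

Let $i$ be large. On $\{\rho/2\leq r\leq\rho\}$ the new metric is $C^2$-close to $\tilde g$, so its Ricci curvature is positive. On $\{\rho/8\leq r\leq\rho/2\}$ it equals $e^{-2\varphi(r)}g_{1,i}$. The strict inequalities \eqref{EQ:r} persist for $g_{1,i}$ on this compact set, so Lemma \ref{L:conformal} gives $\Ric\geq0$ there. Thus $\Ric\geq0$ everywhere, and $\Ric>0$ somewhere. The metric on $Y_F$ has only been rescaled. By (D2), some nearby invariant metric is doubly positive.

It remains to determine the topology of the new half
\[ W=Z_F\cup_{P\times S^1}T, \]
where $Z\cong P\times[0,1]$ is $A$ with a ball around the vertex removed. By Lemma \ref{L:topology}(i), the boundary $\partial W=Y_F$ has fundamental group $\Gamma$.

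The manifold $T$ is a bundle over the circle whose fibre has the homotopy type of a wedge of eight $2$-spheres. By Lemma \ref{L:instanton}, its monodromy $\sigma_*$ is such that $\sigma_*-\mathrm{id}$ is invertible on the second integral homology of the fibre. The Wang sequence shows that $T\to S^1$ is a homology equivalence. Collapsing the complement of a collar in each fibre defines a map $W\to A_F$. It is the identity on $Z_F$ and a homology equivalence from $T$ to $\{r\leq\rho/8\}$. By the Mayer--Vietoris sequence it is a homology equivalence. So $W$ is acyclic by Lemma \ref{L:topology}(ii).

Finally, by Lemma \ref{L:topology}(i), the group $\pi_1(Z_F)$ is generated by loops in $P\times\{\mathrm{pt}\}$, and the circle $\{\mathrm{pt}\}\times S^1$ is trivial in it. In $\pi_1(T)\cong\Z$ the former loops are trivial, and the latter circle is a generator. By van Kampen's theorem $W$ is simply connected. Hence it is contractible.
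\end{proof}

\begin{proof}[End of proof of Theorem \ref{T:closed}]
Suppose that $X^d$ is a closed manifold with a doubly positive metric, such that $A$ is contractible and $\pi_1(Y)\cong\Gamma$. Define $F$ by \eqref{EQ:F}, for any acyclic $N$ with $N\times D^2\subseteq Y$. By Proposition \ref{P:surgery} and Lemma \ref{L:topology}, the $(d+1)$-manifold $X_F$ has the same properties. Starting from Proposition \ref{P:five} and taking for $N\times D^2$ a small ball at each step, we obtain an example $W^n$ for every $n\geq5$.

The double of $W$ is simply connected, and it bounds the contractible manifold $W\times[0,1]$ of dimension at least $6$. By the $h$-cobordism theorem it is diffeomorphic to $S^n$.

Now let $n\geq8$ and $d=n-1$. We vary $N$ in the last step. Let $P_0$ be the complement of an open ball in $P$. The fixed hypersurface $Y^m$ of each of the preceding examples contains a copy of $P_0\times D^{m-3}$ whose inclusion is an isomorphism on $\pi_1$. Indeed, this holds for $Y^3=P$. At each step we can choose $F$ constant on the given copy, and then $Y_F$ contains the product of that copy with a circle.

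Take $k$ parallel copies of $P_0\times D^{d-4}$ in $Y^{d-1}$ and join them by $k-1$ tubes. After rounding corners, this embeds $L_k\times D^{d-4}$ in $Y$, where $L_k$ is the boundary connected sum of $k$ copies of $P_0$. We use the acyclic manifold $N=L_k\times D^{d-6}$.

The homomorphism $\pi_1(L_k)=\Gamma*\dots*\Gamma\to\pi_1(Y)=\Gamma$ is an isomorphism on each factor. Its kernel is therefore free, and an Euler characteristic count gives its rank as $119(k-1)$. Since $d-6\geq1$, the projection $\partial N\to L_k$ has a section. Hence the preimage of $\partial N$ in the universal cover $\widetilde Y$ has first Betti number at least $119(k-1)$.

By Lemma \ref{L:topology}(i), the universal cover of $Y_F$ is $\widetilde Y\times_YY_F$. The circle acts on it, and the fixed point set is this preimage of $\partial N$. The sum of the rational Betti numbers of a closed manifold with a smooth circle action is at least that of the fixed point set \cite[Chapter III]{Br72}. For the universal cover of $Y_F$ this sum therefore tends to infinity with $k$. So the manifolds $Y_F$ realise infinitely many homotopy types.
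\end{proof}

\begin{proof}[Proof of Theorem \ref{T:open} and Corollary \ref{C:convex}]
Apply Lemma \ref{L:end} to the manifolds of Theorem \ref{T:closed}. We obtain a complete metric of positive Ricci curvature on the contractible manifold $M=\operatorname{int}W$. Since $w'=\lambda+t^{-2}$ for large $t$, it has Euclidean volume growth and quadratic curvature decay.

The sets $(R,\infty)\times\partial W$ form a basis of neighbourhoods of infinity, and the inclusions between them are homotopy equivalences. Hence the homotopy type of $\partial W$ is a homeomorphism invariant of $M$. As $\pi_1(\partial W)\neq1$, the manifold $M$ is not homeomorphic to $\R^n$. For $n\geq8$ we obtain infinitely many homeomorphism types.

The domain $A_0\cong W$ of Lemma \ref{L:end} has strictly convex boundary, because $w'(0)>0$. This boundary is a homology sphere by Lefschetz duality. Finally, let $\varepsilon>0$. By \cite[Proposition 2.3]{MRS25}, the metric on $S^n$ can be deformed so that the normal Ricci curvature along $\partial W$ equals $\varepsilon$. The deformation keeps $\Ric>0$, keeps $\partial W$ totally geodesic, and fixes its induced metric $h$. The Jacobi operator is then $\Delta_h+\varepsilon$. It has index one if $\varepsilon$ is smaller than the first positive eigenvalue of $-\Delta_h$.
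\end{proof}

\appendix

\section{A mapping torus of the $E_8$ instanton}\label{appendix}

Let $E$ be the smooth manifold underlying the minimal resolution of $\C^2/\Gamma$. It retracts onto eight spheres of self-intersection $-2$, arranged along the Dynkin diagram $E_8$. A metric $g_E$ on $E$ is \emph{ALE} if there is a diffeomorphism $\Phi$, from the complement of a ball in the flat cone $\HH/\Gamma$ onto the complement of a compact set in $E$, such that
\[ \big|\nabla^k\big(\Phi^*g_E-|dv|^2\big)\big|=O(|v|^{-4-k})\quad\text{for all }k\geq0. \]
We use two theorems of P. Kronheimer \cite{Kr89a,Kr89b}.
\begin{enumerate}
\item[(K1)] Let $\alpha_1,\alpha_2,\alpha_3\in H^2(E;\R)$, and suppose that no integral homology class of self-intersection $-2$ is annihilated by all three. Then they are the K\"ahler classes of an ALE hyperk\"ahler structure on $E$.
\item[(K2)] Two ALE hyperk\"ahler $4$-manifolds whose triples of K\"ahler classes correspond under some diffeomorphism are isomorphic as hyperk\"ahler manifolds.
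\end{enumerate}

The following lemma is a metric form of the classical monodromy of the Milnor fibre $\{z_1^2+z_2^3+z_3^5=1\}$.

\begin{lemma}\label{L:instanton}
There are a Ricci-flat ALE metric $g_E$ on $E$ and an orientation-preserving isometry $\sigma$ of $g_E$ such that $\sigma_*-\mathrm{id}$ is an automorphism of $H_2(E;\Z)$.
\end{lemma}

\begin{proof}
The product $D$ of the Dehn twists in the eight spheres acts on $H^2(E;\Z)$ as a Coxeter element of $E_8$. Its characteristic polynomial is the $30$th cyclotomic polynomial
\[ p(t)=t^8+t^7-t^5-t^4-t^3+t+1. \]
Let $\zeta=e^{2\pi i/30}$, and choose $0\neq\alpha\in H^2(E;\Q(\zeta))$ with $D^*\alpha=\zeta\alpha$. The eight Galois conjugates of $\alpha$ are eigenvectors with distinct eigenvalues, so they form a basis. Hence $\alpha$ annihilates no non-zero integral class.

By (K1) there is an ALE hyperk\"ahler structure $(g_E,\omega_1,\omega_2,\omega_3)$ with $[\omega_1]=0$ and $[\omega_2+i\omega_3]=\alpha$. Multiplying $\omega_2+i\omega_3$ by $\zeta$ gives a second hyperk\"ahler structure with the same metric. Its K\"ahler classes are the pull-backs of the first ones under $D$. By (K2) there is an isometry $\sigma$ of $g_E$ with
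\[ \sigma^*\omega_1=\omega_1,\qquad\sigma^*(\omega_2+i\omega_3)=\zeta(\omega_2+i\omega_3). \]
It preserves the orientation, and $\sigma^*$ has the eigenvalue $\zeta$. Since $p$ is irreducible over $\Q$ and has degree $8$, it is the characteristic polynomial of $\sigma_*$. Thus $\det(\mathrm{id}-\sigma_*)=p(1)=1$.
\end{proof}

For $\ell,\tau>0$, let $T(\tau)$ be the quotient of $(E\times\R,\ \tau^2g_E+du^2)$ by the relation $(\sigma(e),u)\sim(e,u+\ell)$. It is Ricci-flat and fibres over $\R/\ell\Z$.

\begin{lemma}\label{L:torus}
For every $\ell>0$ there are $\xi\in\operatorname{Im}\HH$ and $\tau_i\to0$ with the following property. Given $0<r_1<r_2$, for large $i$ there are embeddings
\[ \Psi_i\colon\{v\in\HH/\Gamma\mid r_1\leq|v|\leq r_2\}\times\R/\ell\Z\longrightarrow T_i=T(\tau_i) \]
over $\R/\ell\Z$ whose induced metrics converge smoothly to the flat metric \eqref{EQ:flat}. The image of $\Psi_i$ is an outer collar of a compact domain, which is a subbundle of $T_i$ whose fibres are deformation retracts of $E$.
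\end{lemma}

\begin{proof}
Set $\Phi_\tau(v)=\Phi(v/\tau)$. As $\tau\to0$, the metrics $\Phi_\tau^*(\tau^2g_E)$ converge smoothly to $|dv|^2$ on compact subsets of the punctured cone. The maps $\sigma_\tau=\Phi_\tau^{-1}\sigma\Phi_\tau$ are isometries of these metrics. Since $\sigma$ moves a fixed base point of $E$ by a finite distance, we have $|\sigma_\tau(v)|\to|v|$ locally uniformly. Along a sequence $\tau_i\to0$, the maps $\sigma_{\tau_i}$ therefore converge smoothly on compact sets to an orientation-preserving isometry $\sigma_0$ of the cone.

The map $\sigma_0$ lifts to $v\mapsto q_1vq_2$, where $q_1,q_2\in S^3$ and $q_1$ normalises $\Gamma$. The group $\Gamma$ is its own normaliser in $S^3$. Hence $\sigma_0(v)=ve^{\ell\xi}$ on $\HH/\Gamma$ for some $\xi\in\operatorname{Im}\HH$.

On the given annulus, $\sigma_{\tau_i}^{-1}\sigma_0$ converges smoothly to the identity. Interpolating along short geodesics, we obtain embeddings $J_{i,u}$ of the annulus into the cone, for $u\in[0,\ell]$. They equal the identity for $u$ near $0$ and $\sigma_{\tau_i}^{-1}\sigma_0$ for $u$ near $\ell$, and they converge to the identity smoothly in both variables. Define
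\[ \Psi_i(v,u)=\big(\Phi_{\tau_i}(J_{i,u}(ve^{-u\xi})),\ u\big). \]
For $u$ near $\ell$ this is
\[ \big(\sigma^{-1}\Phi_{\tau_i}(ve^{-(u-\ell)\xi}),\ u\big)\sim\big(\Phi_{\tau_i}(ve^{-(u-\ell)\xi}),\ u-\ell\big), \]
so $\Psi_i$ closes up smoothly. The induced metrics converge to the pull-back of $|dv|^2+du^2$ under $(v,u)\mapsto(ve^{-u\xi},u)$, which is \eqref{EQ:flat}. In each fibre, the image of $\{|v|=r_1\}$ is a small perturbation of a large coordinate cross-section of the end of $E$. It therefore bounds a compact deformation retract of $E$.
\end{proof}

\begin{thebibliography}{CMM24}

\bibitem[An90]{An90} M. T. Anderson, \emph{Short geodesics and gravitational instantons}, J. Differential Geom. \textbf{31} (1990), 265--275.

\bibitem[BH22]{BH22} C. B\"ar and B. Hanke, \emph{Local flexibility for open partial differential relations}, Comm. Pure Appl. Math. \textbf{75} (2022), 1377--1415.

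\bibitem[Be87]{Be87} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem[Br72]{Br72} G. E. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem[BNS26]{BNS26} E. Bru\`e, A. Naber and D. Semola, \emph{Compact manifolds with unbounded nilpotent fundamental groups and positive Ricci curvature}, preprint.

\bibitem[BPS24]{BPS24} E. Bru\`e, A. Pigati and D. Semola, \emph{Topological regularity and stability of noncollapsed spaces with Ricci curvature bounded below}, preprint, 2024.

\bibitem[CC97]{CC97} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. \textbf{46} (1997), 406--480.

\bibitem[CG72]{CG72} J. Cheeger and D. Gromoll, \emph{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. \textbf{96} (1972), 413--443.

\bibitem[CMM24]{CMM24} O. Chodosh, D. Maximo and A. Mukherjee, \emph{Complete Riemannian 4-manifolds with uniformly positive scalar curvature}, preprint, 2024.

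\bibitem[Eh76]{Eh76} P. Ehrlich, \emph{Metric deformations of curvature. I. Local convex deformations}, Geom. Dedicata \textbf{5} (1976), 1--23.

\bibitem[FL14]{FL14} A. Fraser and M. Li, \emph{Compactness of the space of embedded minimal surfaces with free boundary in three-manifolds with nonnegative Ricci curvature and convex boundary}, J. Differential Geom. \textbf{96} (2014), 183--200.

\bibitem[GH78]{GH78} G. W. Gibbons and S. W. Hawking, \emph{Gravitational multi-instantons}, Phys. Lett. B \textbf{78} (1978), 430--432.

\bibitem[Ha82]{Ha82} R. S. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. \textbf{17} (1982), 255--306.

\bibitem[Kr89a]{Kr89a} P. B. Kronheimer, \emph{The construction of ALE spaces as hyper-K\"ahler quotients}, J. Differential Geom. \textbf{29} (1989), 665--683.

\bibitem[Kr89b]{Kr89b} P. B. Kronheimer, \emph{A Torelli-type theorem for gravitational instantons}, J. Differential Geom. \textbf{29} (1989), 685--697.

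\bibitem[Li13]{Li13} G. Liu, \emph{3-manifolds with nonnegative Ricci curvature}, Invent. Math. \textbf{193} (2013), 367--375.

\bibitem[MRS25]{MRS25} D. Maximo, P. Reiser and D. Semola, \emph{Ricci curvature and minimal hypersurfaces with large Betti numbers}, arXiv:2507.17305.

\bibitem[Me00]{Me00} X. Menguy, \emph{Noncollapsing examples with positive Ricci curvature and infinite topological type}, Geom. Funct. Anal. \textbf{10} (2000), 600--627.

\bibitem[Ne48]{Ne48} M. H. A. Newman, \emph{Boundaries of ULC sets in Euclidean $n$-space}, Proc. Nat. Acad. Sci. U.S.A. \textbf{34} (1948), 193--196.

\bibitem[Pe94]{Pe94} G. Perelman, \emph{Manifolds of positive Ricci curvature with almost maximal volume}, J. Amer. Math. Soc. \textbf{7} (1994), 299--305.

\bibitem[Pe97]{Pe97} G. Perelman, \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, in: Comparison geometry, MSRI Publ. \textbf{30}, 1997, 157--163.

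\bibitem[ScY82]{ScY82} R. Schoen and S.-T. Yau, \emph{Complete three-dimensional manifolds with positive Ricci curvature and scalar curvature}, in: Seminar on Differential Geometry, Ann. of Math. Stud. \textbf{102}, 1982, 209--228.

\bibitem[SW15]{SW15} C. Searle and F. Wilhelm, \emph{How to lift positive Ricci curvature}, Geom. Topol. \textbf{19} (2015), 1409--1475.

\bibitem[ShY91]{ShY91} J.-P. Sha and D.-G. Yang, \emph{Positive Ricci curvature on the connected sums of $S^n\times S^m$}, J. Differential Geom. \textbf{33} (1991), 127--137.

\bibitem[Sw25]{Sw25} P. Sweeney Jr., \emph{Positive curvature conditions on contractible manifolds}, preprint, 2025.

\bibitem[Sw26]{Sw26} P. Sweeney Jr., \emph{Topology of tame contractible $n$-manifolds, $n=6,7$, with positive biRicci curvature and Ricci lower bounds}, arXiv:2610.08686.

\bibitem[Wr02]{Wr02} D. Wraith, \emph{Deforming Ricci positive metrics}, Tokyo J. Math. \textbf{25} (2002), 181--189.

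\bibitem[Zh24]{Zh24} S. Zhou, \emph{A family of 4-manifolds with nonnegative Ricci curvature and prescribed asymptotic cone}, preprint, 2024.

\end{thebibliography}

\end{document}
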